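\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Prob}{\mathbf{P}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
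\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Galois Groups of Periodic Points]
{Galois Groups of Periodic Points and Potential Theory on the Berkovich Line}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A polynomial of degree $d$ has about $d^n$ points of period $n$. Over a
number field one expects, outside special cases, that each of them has
degree close to $d^n$. We prove this up to a power of $n$, for all large
$n$, for almost every polynomial of each degree $d \ge 3$. We also show
that the Galois group of the $n$-cycles contains a product of at most
$n^{O(1)}$ alternating groups which together move all the cycles. In
particular, only finitely many periodic points can be expressed by radicals.
The only hypothesis is that the degree of the polynomial drops by one
modulo some prime not dividing $d-1$.

We first describe the action of inertia on the filled Julia set at that
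prime. We then prove an energy inequality on the Berkovich line, construct
an auxiliary curve which controls pairs of periodic points, and combine
these to bound degrees from below. A lemma on permutation groups completes
the argument.

Large Galois groups were known for generic polynomials by work of Bousch and
Morton, but Hilbert's irreducibility theorem transfers those results to
number fields only finitely many periods at a time. For a fixed polynomial
of the kind considered here, the best lower bound we have found in the
literature for the degree of an arbitrary point of period $n$ is of order
$n/\log n$.
\end{abstract}

\maketitle

\tableofcontents

\section{Periodic points and their Galois groups.}
\label{SecA}

Let $K$ be a number field, and let
\begin{equation*}
f(T) \ = \ a_d T^d + a_{d-1} T^{d-1} + \cdots + a_0 \ \in \ K[T]
\end{equation*}
have degree $d \ge 3$. In this section we state the main theorem, compare
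it with earlier work, and fix notation.

\subsection{The main theorem.}

Write $f^n$ for the $n^{th}$ iterate of $f$. By the period of a point we
always mean its exact period. Let $\Omega_n$ be the set of cycles of period
$n$ in $\Kbar$, and let $\Phi_n$ be the $n^{th}$ dynatomic polynomial, so
that $f^n(T) - T = \prod_{m | n} \Phi_m(T)$. By a theorem of Fatou, only
finitely many cycles have a root of unity as multiplier. Hence for large
$n$ the roots of $\Phi_n$ are simple and are exactly the points of period
$n$ (see \cite{Sil}, \S 4.1), and $\#\Omega_n \sim d^n/n$.

\begin{definition} \label{DefA1}
The polynomial $f$ \emph{degenerates tamely} at a finite place $v$ of $K$ if
\begin{equation*}
|a_i|_v \le 1 \ \text{ for all $i$}, \qquad |a_d|_v < 1, \qquad
|(d-1) a_{d-1}|_v = 1 \ .
\end{equation*}
\end{definition}

\begin{example}
For any $a_1, a_0 \in \ZZ$, the cubic $3T^3 + T^2 + a_1 T + a_0$ degenerates
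tamely at $3$.
\end{example}

\begin{example} \label{ExA2}
Almost every polynomial of degree $d$ over $\cO_K$ degenerates tamely at some
place, if the coefficients are counted in expanding boxes relative to a
$\ZZ$-basis of $\cO_K$. Indeed, at a place $v \nmid d-1$ the condition is a
congruence of density $(Nv-1)/(Nv)^2$. These congruences are independent,
and the sum of their densities diverges.
\end{example}

\begin{theorem} \label{ThmMain}
For each $d \ge 3$ there is a number $\kappa = \kappa(d)$ with the following
property. Let $K$ be a number field, and let $f \in K[T]$ be a polynomial of
degree $d$ which degenerates tamely at some place. Then for all
$n \ge n_0(K,f)$,

$A)$ Each point $x$ of period $n$ satisfies
\begin{equation*}
[K(x):K] \ \ge \ d^n / n^{\kappa} \ .
\end{equation*}

$B)$ If $x$ and $y$ have period $n$ and lie in different cycles, then
\begin{equation*}
[K(x,y):K(x)] \ \ge \ d^n / n^{\kappa} \ .
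\end{equation*}

$C)$ There is a Galois-invariant partition
$\Omega_n = \Omega_{n,1} \cup \cdots \cup \Omega_{n,J}$, in which
$J \le n^{\kappa}$ and each part has at least $n^{-\kappa} \#\Omega_n$
elements, such that the image of $\Gal(\Kbar/K)$ in $\Sym(\Omega_n)$ contains
\begin{equation*}
\Alt(\Omega_{n,1}) \times \cdots \times \Alt(\Omega_{n,J}) \ .
\end{equation*}
\end{theorem}

\begin{corollary} \label{CorMain}
Let $f$ be as in Theorem \ref{ThmMain}.

$A)$ For large $n$, $\Phi_n$ has at most $n^{\kappa}$ irreducible factors
over $K$.

$B)$ As $D \rightarrow \infty$, the number of periodic points of degree at
most $D$ over $K$ is $\gg D$ and $\ll D (\log D)^{\kappa}$.

$C)$ The splitting field $K_n$ of $\Phi_n$ satisfies
$\log [K_n:K] \sim d^n \log d$.

$D)$ Only finitely many periodic points lie in solvable extensions of $K$.
\end{corollary}

The Galois group of $\Phi_n$ always embeds in the wreath product
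$(\ZZ/n\ZZ) \wr \Sym(\Omega_n)$. Part (C) says that the logarithms of the
orders of the two groups are asymptotically equal.

\begin{remark}
We do not prove that $\Phi_n$ is irreducible, or that its number of factors
is bounded. The theorem does not apply to quadratic polynomials, or to
polynomials with good reduction everywhere. We have made no attempt to
optimize $\kappa$.
\end{remark}

\subsection{Earlier work.}

For power maps, Chebyshev polynomials and Latt\`es maps, periodic points come
from torsion points, and their Galois theory rests on the group law. For
$T^d + t$ over $\QQ(t)$, Bousch \cite{Bou} (for $d = 2$) and Morton
\cite{Mor} showed that the Galois group of $\Phi_n$ is the full wreath
product. For each $n$ this persists at rational values of $t$ outside a thin
set, but the thin set depends on $n$; Krumm \cite{Kru} has studied it for
some small $n$.

For a fixed map over a number field, Baker's estimate \cite{Bak} for
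dynamical Green's functions shows that a field of degree $D$ contains
$O(D \log D)$ preperiodic points. This gives $[K(x):K] \gg n/\log n$ for a
point of period $n$. Yap and Dinh \cite{Y-D} obtain an exponential lower
bound, in any dimension, for the degree of the field generated by all the
points of period $n$ together; for our polynomials,
Corollary~\ref{CorMain}(C) shows that this degree is doubly exponential.
Ferraguti and Pagano \cite{F-P}, following a special case due to Looper
\cite{Loo}, proved that a non-exceptional rational map has only finitely many
preperiodic points in the maximal abelian extension. This should be compared
with Corollary~\ref{CorMain}(D).

Several ingredients below are borrowed. The potential theory is that of
Rumely and Baker (\cite{R-B}, \cite{B-R}). The $N \log N$ bound for the energy
at each place is due to Benedetto \cite{Ben} and Baker \cite{Bak}, and
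Corollary~\ref{CorC2} is a form of the quantitative equidistribution theorem
of Favre and Rivera-Letelier \cite{F-RL}. The idea of playing local Galois
theory against equidistribution on a filled Julia set appears in \cite{Loo}.
The idea of trapping pairs of points on a periodic curve appears in
\cite{F-P}, and we use the classification of such curves by Medvedev and
Scanlon \cite{M-S}.

\subsection{Outline and notation.}

The idea of the proof is as follows. An orbit which stays close to the unit
disc for a long time without entering it is highly ramified at $v$. If the
first such stay begins at time $k$, then inertia produces many conjugates
whose orbits remain together until time $k$. If $d^k$ exceeds the degree of
the point, these clusters have more energy than the product formula allows.
So most long stays must be preceded by earlier ones, and we will see that
this forces the period to be at most $k + O(\log k)$.

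From now on $f$ degenerates tamely at $v$. The letter $C$ denotes positive
constants depending only on $K$, $f$ and $v$. We write $x_i = f^i(x)$,
allowing $i < 0$ when $x$ is periodic, and $\deg(x) = [K(x):K]$. Note that all
points of a cycle generate the same field.

For each place $w$ of $K$, fix an embedding $\Kbar \subset \CC_w$. Given a
condition on some algebraic numbers and number fields, $\Prob[\, \cdot \,]$
denotes the probability that the condition holds after all of them are
replaced by their images under a single Haar-random
$\tau \in \Gal(\Kbar/K)$. Thus for $U, V \subset \CC_v$,
$\Prob[x \in U, \ y \in V]$ is the proportion of the conjugates of the pair
$(x,y)$ which lie in $U \times V$.

\section{Dynamics at the degenerate place.}
\label{SecB}

In this section we describe the filled Julia set of $f$ in $\CC_v$ and the
action of inertia on it. Write $| \cdot |$ for $| \cdot |_v$ and $B(a,r)$ for
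the closed disc with center $a$ and radius $r$, and put
\begin{equation*}
q = d-1 \ge 2, \qquad \theta = q/d, \qquad R = |a_d|^{-1} > 1, \qquad
\nu = \ord_v(a_d) \ .
\end{equation*}

\subsection{Itineraries.}

By the Newton polygon, $f(T) = a_d (T-b) f_0(T)$, where $|b| = R$ and $f_0$ is
monic of degree $q$ with all its roots in $B(0,1)$. Put
\begin{equation*}
B_0 \ = \ B(0,R^{1/q}), \qquad B_1 \ = \ B(b,R^{2-q}) \ .
\end{equation*}
These discs are at distance $R$ from each other.

\begin{lemma} \label{LemB1} \

$A)$ If $|x| \le 1$ then $|f(x)| \le 1$. If $|x| > 1$ then
$|f(x)| = |x|^q |x-b|/R$.

$B)$ $f^{-1}(B(0,R)) = B_0 \cup B_1$, and $f$ maps $B_0$ and $B_1$ onto
$B(0,R)$ with degrees $q$ and $1$ respectively.

$C)$ For $x, y \in B(0,R)$ we have $|f(y)-f(x)| \le R^{q-1} |y-x|$.

$D)$ If $x \in B_0 \cup B_1$, $|x| > 1$ and $|y-x| < |x|$, then
\begin{equation*}
|f(y)-f(x)| \ = \ |x|^{q-1} |y-x| \ .
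\end{equation*}
\end{lemma}

\begin{proof}
Part (A) follows from the integrality of the $a_i$ and the factorization of
$f$, and (B) follows from (A). Part (C) follows from
\begin{equation*}
f(y)-f(x) \ = \ (y-x) \sum_{i=1}^d a_i (x^{i-1} + x^{i-2} y + \cdots + y^{i-1}) \ .
\end{equation*}
For (D), first suppose $x \in B_0$. Since $|q a_q| = 1$, the term $i = q$ in
this sum has absolute value $|x|^{q-1}$. Since $1 < |x| < R$, the other terms
are smaller. If $x \in B_1$, write instead
\begin{equation*}
f(y)-f(x) \ = \ a_d (y-x) f_0(y) + a_d (x-b) (f_0(y)-f_0(x)) \ .
\end{equation*}
The first term has absolute value $R^{q-1}|y-x|$, and for $y \ne x$ the second
is smaller because $|x-b| < R$.
\end{proof}

Let $\cK \subset \CC_v$ be the set of points with bounded orbit. It contains
all preperiodic points, and $\cK \subset B_0 \cup B_1$ by Lemma~\ref{LemB1}.
The \emph{itinerary} of $x \in \cK$ is the sequence
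$\varepsilon_0 \varepsilon_1 \varepsilon_2 \cdots$ of zeros and ones with
$x_i \in B_{\varepsilon_i}$. The \emph{level} $\ell(x)$ is the number of
initial zeros in it. By Lemma~\ref{LemB1}(A), $\ell(x) = \infty$ if and only
if $|x| \le 1$, and otherwise
\begin{equation} \label{FB1}
|x| \ = \ R^{1/q^{\ell(x)}} \ .
\end{equation}
For integers $l, L \ge 1$, put
\begin{align*}
U_l &= \{ x \in \cK : \ell(x) \ge l \} \ \subset \ B(0,R^{1/q^l}) \ , \\
W_L &= \{ x \in \cK : \ell(x) = \ell(x_1) = 0, \ \ell(x_2) = L \} \ .
\end{align*}
Thus $U_l$ and $W_L$ consist of the points whose itineraries begin with $0^l$
and $110^L1$ respectively.

\subsection{The local height and the canonical measure.}

Let $g = \lim d^{-n} \log^+ |f^n|$ be the Call-Silverman local height,
extended to the Berkovich affine line, and let $\mu$ be the canonical
probability measure of $f$. We need the following standard facts
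(\cite{R-B}, \S 7; \cite{B-R}, Chapter 10). The function $g$ is continuous and
nonnegative, satisfies $g \circ f = d \cdot g$, and vanishes on $\cK$ and on
$\supp(\mu)$. Up to an additive constant it equals
$\int \log \delta(\,\cdot\,,\eta)_{\infty} \, d\mu(\eta)$, where
$\delta(\,\cdot\,,\cdot\,)_{\infty}$ is the Hsia kernel. Finally,
$f^*(\mu) = d \cdot \mu$.

Itineraries are defined on $\supp(\mu)$ by using the Berkovich discs
corresponding to $B_0$ and $B_1$. If $\cA \subset \cK$ is defined by a
condition on the itinerary, $\mu(\cA)$ will mean the measure of the set
defined by the same condition. By $f^*(\mu) = d \cdot \mu$ and
Lemma~\ref{LemB1}(B), the symbols $\varepsilon_i$ are independent under $\mu$,
and each is $0$ with probability $\theta$. Hence for $j \ge 1$
\begin{equation} \label{FB2}
\mu(U_l) = \theta^l, \quad \mu(W_L) = d^{-3} \theta^L, \quad
\mu(U_l \cap f^{-j}(W_L)) \le \theta^l \mu(W_L) \ .
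\end{equation}
(The last set is empty if $j < l$.)

For a closed disc $B$, let $g(B) = \sup_{x \in B} g(x)$ be the value of $g$ at
the corresponding Berkovich point, and let $\mu(B)$ be the mass of the
corresponding closed Berkovich disc. By Lemma~\ref{LemB1}(A),
$g(x) = \log|x| - q^{-1} \log R$ for $|x| > R$. Thus
\begin{equation*}
g_0 \ := \ g(B(0,R)) \ = \ (1 - 1/q) \log R \ > \ 0 \ ,
\end{equation*}
and $g(x) \le g_0$ if and only if $|x| \le R$. The integral formula for $g$
gives
\begin{equation} \label{FB3}
g(B(a,r)) \ = \ g_0 - \int_r^R \mu(B(a,s)) \, \frac{ds}{s}
\qquad (|a| \le R, \ 0 \le r \le R) \ .
\end{equation}
For $x \in \cK$ and $k \ge 0$, let $r_k(x)$ be the largest $r$ such that
$f^k(B(x,r)) \subset B(0,R)$. Then
\begin{equation} \label{FB4}
g(B(x,r_k(x))) \ = \ \int_0^{r_k(x)} \mu(B(x,s)) \, \frac{ds}{s}
\ = \ g_0 d^{-k} \ .
\end{equation}
Put $\lambda_k(x) = \prod_{i=0}^{k-1} |x_i|^{q-1}$.

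\begin{lemma} \label{LemB2}
Let $x \in \cK$ and $k \ge 1$. Then $r_k(x) \ge R^{1-k(q-1)}$. If
$\ell(x_{k-1}) = 0$, then $r_k(x) \ge R/\lambda_k(x)$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{LemB1}(C). For the second, note
that $|x_{k-1}| = R$, and so $|x_i| > 1$ for all $i < k$. Suppose
$|y-x| \le R/\lambda_k(x)$. For $i < k$ we have
\begin{equation*}
\lambda_i(x) |y-x| \ \le \ R/|x_{k-1}|^{q-1} \ \le \ 1 \ < \ |x_i| \ .
\end{equation*}
By Lemma~\ref{LemB1}(D) and induction, $|y_i - x_i| = \lambda_i(x)|y-x|$ for
all $i \le k$. In particular $|y_k - x_k| \le R$.
\end{proof}

\subsection{The action of inertia.}

Let $I \subset \Gal(\Kbar/K)$ be the inertia group determined by the embedding
$\Kbar \subset \CC_v$. It preserves absolute values, and hence itineraries.
Let $I_l$ be the normal subgroup of $I$ fixing all the $q^l$-th roots of
$a_d$. Since $v \nmid q$, the group $I$ fixes the $q^l$-th roots of unity, so
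$[I:I_l] \le q^l$.

\begin{proposition} \label{PropB3}
Let $x \in \cK \cap \Kbar$, and let $l, L \ge 1$.

$A)$ If $\ell(x) = L$, the $I_l$-orbit of $x$ has at least $q^{L-l}/\nu$
points.

$B)$ If $x$ is periodic and its cycle does not meet $U_l$, then $I_l$ fixes
$x$.

$C)$ Suppose $x_i \notin U_l$ for $0 \le i < k$, and $x_k \in W_L$. Then the
$I_l$-orbit of $x$ has at least $q^{L-l}/\nu$ points, and all of them lie
within distance $R^{1-q} r_{k+1}(x)$ of $x$.
\end{proposition}

\begin{proof}
For (A), formula (\ref{FB1}) gives $\ord_v(x) = -\nu/q^L$. The size of the
$I$-orbit of $x$ is the ramification index of $K_v(x)/K_v$, so it is at least
$q^L/\nu$. This orbit splits into at most $q^l$ orbits under $I_l$, all of the
same size.

Now take $\sigma \in I_l$. If $x_i \notin U_l$ and $\alpha$ is a
$q^{\ell(x_i)}$-th root of $a_d$, then $\sigma$ fixes $\alpha$, and
$|\alpha x_i| = 1$ by (\ref{FB1}). As $\sigma$ acts trivially on the residue
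field, $|\sigma x_i - x_i| < |x_i|$. Thus Lemma~\ref{LemB1}(D) shows that
whenever $x_0, \ldots, x_{j-1} \notin U_l$,
\begin{equation} \label{FB5}
|\sigma x_j - x_j| \ = \ \lambda_j(x) \, |\sigma x - x| \ .
\end{equation}

For (B), take $j$ to be the period of $x$, and note that $\lambda_j(x) > 1$.

For (C), the orbit of $x$ maps onto the orbit of $x_{k+2}$, to which (A)
applies. Since $\ell(x_k) = 0$, we can take $j = k+1$ in (\ref{FB5}). Both
$x_{k+1}$ and $\sigma x_{k+1}$ lie in $B_1$, so by Lemma~\ref{LemB2}
\begin{equation*}
|\sigma x - x| \ \le \ R^{2-q}/\lambda_{k+1}(x) \ \le \ R^{1-q} r_{k+1}(x) \ .
\qedhere
\end{equation*}
\end{proof}

\subsection{Periodic curves.}

We will use two facts about a polynomial $f$ in characteristic $0$ which is
not conjugate to $T^d$ or to plus or minus a Chebyshev polynomial. Both are
stated in (\cite{Ngu}, \S 2). The first is the theorem of Medvedev and Scanlon
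\cite{M-S}: a geometrically irreducible curve in $\PP^1 \times \PP^1$ which is
periodic under $f \times f$, and is neither horizontal nor vertical, has the
form $T_2 = \psi(T_1)$ or $T_1 = \psi(T_2)$, where $\psi$ is a polynomial
commuting with an iterate of $f$. The second goes back to Ritt. Among the
polynomials of degree at least $2$ commuting with an iterate of $f$, let
$\psi_0$ have least degree. Then each nonconstant polynomial commuting with an
iterate of $f$ has the form $\psi_0^s \circ \phi$, where $s \ge 0$ and $\phi$
is a linear polynomial commuting with an iterate of $f$.

\begin{proposition} \label{PropB4}
Each geometrically irreducible curve which is periodic under $f \times f$, and
is neither horizontal nor vertical, is given by $T_2 = f^s(T_1)$ or
$T_1 = f^s(T_2)$ for some $s \ge 0$.
\end{proposition}

\begin{proof}
The set $\cK$ is contained in $B_0 \cup B_1$ and meets both discs, so it is
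not a disc. Hence $f$ is not conjugate to a polynomial with good reduction,
and the facts above apply.

Suppose a linear polynomial $\phi$ commutes with $f^r$. Every fibre of $f^r$
has centroid $c = -a_{d-1}/(d a_d)$, so $\phi$ fixes $c$. The inverse of
$f : B_1 \rightarrow B(0,R)$ is a contraction, so there is exactly one point
$\beta$ with itinerary $111 \cdots$, and it is fixed by $f$. By
Lemma~\ref{LemB1}(D), and because $|f'| \le 1$ on $B(0,1)$, it is the only
fixed point of $f^r$ whose multiplier has absolute value $R^{r(q-1)}$. Thus
$\phi$ fixes $\beta$. Now $|\beta + a_{d-1}/a_d| \le 1$, while
$|c + a_{d-1}/a_d| = |q/d| R \ge R$. So $\beta \ne c$, and $\phi$ is the
identity.

It follows that $f$ is an iterate of $\psi_0$, and it remains to show that $f$
is indecomposable. Over the completion of $\CC_v(t)$ in the Gauss norm,
$f(T)-t$ is the product of a linear factor and a factor of degree $d-1$, which
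is irreducible because its reduction is. Hence the monodromy group of $f$ is
doubly transitive, and in particular primitive.
\end{proof}

\section{The energy inequality.}
\label{SecC}

In this section we use the product formula to bound two quantities attached to
a set of conjugate preperiodic points. One measures its deviation from $\mu$
at large scales, and the other measures its clustering at small scales.

\subsection{The basic estimate.}

Let $\cT$ be the tree of closed discs $B \subset B(0,R)$ of positive radius.
Give it the logarithmic path length measure $\rho$, so that
\begin{equation*}
\int_{\cT} \varphi \, d\rho \ = \
\int_0^R \ \sum_{\text{$B$ of radius $r$}} \varphi(B) \ \frac{dr}{r} \ .
\end{equation*}
Put $\cT_k = \{ B \in \cT : g(B) > g_0 d^{-k} \}$. Given a set $Y \subset \cK$
with $N$ elements, write $N_B = \#(Y \cap B)$, and define
\begin{equation*}
A_k(Y) = \int_{\cT_k} (N_B - N \mu(B))^2 \, d\rho \ , \qquad
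S_k(Y) = \sum_{\substack{x, y \in Y \\ x \ne y}} \log^+ \frac{r_k(x)}{|x-y|} \ .
\end{equation*}

We will also need a basis for the polynomials which is adapted to $f$. If
$j = \sum_i j_i d^i$ is the base $d$ expansion of $j \ge 0$, put
\begin{equation*}
e_j(T) \ = \ \prod_i (f^i(T))^{j_i} \ ,
\end{equation*}
a polynomial of degree $j$. The preperiodic points are bounded at each place,
and are integral at almost all places. Hence there are constants
$C_w \ge 0$, almost all zero, such that for each preperiodic $x \in \Kbar$
\begin{equation} \label{FC1}
\log |e_j(x)|_w \ \le \ C_w k \qquad \text{if $j < d^k$.}
\end{equation}

\begin{proposition} \label{PropC1}
Let $F/K$ be a finite extension, and let $x \in \Kbar$ be preperiodic. Let $Y$
be the set of conjugates of $x$ over $F$, and put $N = \#Y$. If $k \ge 1$ and
$N \le d^k$, then
\begin{equation*}
\int_{\Gal(\Kbar/K)} \big( A_k(\tau Y) + S_k(\tau Y) \big) \, d\tau
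\ \le \ C N k \ .
\end{equation*}
The constant does not depend on $F$.
\end{proposition}

\begin{proof}
Put $\gamma_w = |a_d|_w^{-1/q}$. For any set $Z$ of $N$ preperiodic points,
consider the energy
\begin{equation*}
\cE_w(Z) \ = \ \sum_{\substack{y, z \in Z \\ y \ne z}}
\log \frac{\gamma_w}{|y-z|_w} \ .
\end{equation*}

First we bound $\cE_w(Z)$ from below at an arbitrary place. If $s(j)$ is the
sum of the base $d$ digits of $j$, the leading coefficient of $e_j$ has
absolute value $\gamma_w^{s(j)-j}$. Vandermonde's formula gives
\begin{equation*}
\cE_w(Z) \ = \ -2 \log \big| \det (e_j(z))_{0 \le j < N, \, z \in Z} \big|_w
+ 2 \log \gamma_w \sum_{j < N} s(j) \ .
\end{equation*}
Here $s(j) \le qk$ and $N! \le d^{kN}$. By (\ref{FC1}) there are constants
$C_w'$, almost all zero, with
\begin{equation} \label{FC2}
\cE_w(Z) \ \ge \ -C_w' N k \ .
\end{equation}

Next we refine this at $v$. Since $\log(R/\gamma_v) = g_0$,
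\begin{equation*}
\cE_v(Z) \ = \ \int_{\cT} N_B (N_B - 1) \, d\rho \ - \ N(N-1) g_0 \ .
\end{equation*}
By (\ref{FB3}), the integral of $\mu(B)$ over the discs containing a given
Berkovich point is at most $g_0$, with equality for points of $\cK$. Summing
over $Z$, and integrating against $\mu$, we obtain
\begin{equation*}
\int_{\cT} N_B \, \mu(B) \, d\rho \ = \ N g_0 \ , \qquad
\int_{\cT} \mu(B)^2 \, d\rho \ \le \ g_0 \ .
\end{equation*}
Therefore
\begin{equation*}
\cE_v(Z) \ \ge \ \int_{\cT}
\big( N_B(N_B-1) - 2 N N_B \, \mu(B) + N^2 \mu(B)^2 \big) \, d\rho \ .
\end{equation*}
On $\cT_k$ write the integrand as $(N_B - N\mu(B))^2 - N_B$. By
Lemma~\ref{LemB2},
\begin{equation*}
\int_{\cT_k} N_B \, d\rho \ = \ \sum_{z \in Z} \log \frac{R}{r_k(z)}
\ \le \ N k (q-1) \log R \ .
\end{equation*}
On $\cT \backslash \cT_k$, the first term of the integrand integrates to
$S_k(Z)$. The second integrates to $-2N^2 g_0 d^{-k} \ge -2N g_0$, by
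(\ref{FB4}), and the third is nonnegative. Thus
\begin{equation} \label{FC3}
\cE_v(Z) \ \ge \ A_k(Z) + S_k(Z) - C N k \ .
\end{equation}

Finally, apply the product formula to $a_d$ and to the norm from $F$ to $K$ of
the product of the differences of distinct points of $Y$. With the usual
weights $n_w > 0$, it says that
$\sum_w n_w \int \cE_w(\tau Y) \, d\tau = 0$. Combining this with (\ref{FC3})
at $v$ and (\ref{FC2}) at the other places gives the result.
\end{proof}

\subsection{Equidistribution and clusters.}

The bound for $A_k$ shows that itineraries of conjugates are equidistributed
for almost $\log_d(\deg(x))$ steps.

\begin{corollary} \label{CorC2}
Let $x$ be preperiodic, of degree $D \ge 2$, and let $\cA \subset \cK$ be
defined by a condition on the first $t$ symbols of the itinerary. Then
\begin{equation*}
\big| \, \Prob[x \in \cA] - \mu(\cA) \, \big| \ \le \
C \Big( \frac{d^t \log D}{D} \Big)^{1/2} \ .
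\end{equation*}
\end{corollary}

\begin{proof}
Let $Y$ be the set of conjugates of $x$ over $K$, and put
$k = \lceil \log_d D \rceil$. We can assume $1 \le t \le k$, as otherwise the
assertion is trivial.

For $g_0 d^{-t} < u < g_0 d^{1-t}$, let $\cL_u$ be the set of $B \in \cT$ with
$g(B) = u$ and $\mu(B) > 0$. By (\ref{FB3}) these discs are disjoint. Since
$g$ vanishes on $\cK$ and $\supp(\mu)$, they cover $\cK$ and their masses add
up to $1$. If $B \in \cL_u$ and $i < t$, then $g(f^i(B)) < g_0$. So $f^i(B)$
has radius less than $R$, and cannot meet both $B_0$ and $B_1$. Thus the first
$t$ symbols are constant on $B$, and likewise on the corresponding Berkovich
disc. Writing $\eta$ for the quantity to be bounded, the Cauchy-Schwarz
inequality gives
\begin{equation*}
D^2 \eta^2 \ \le \ \Big( \sum_{B \in \cL_u} |N_B - D\mu(B)| \Big)^2
\ \le \ \sum_{B \in \cL_u} \frac{(N_B - D\mu(B))^2}{\mu(B)} \ .
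\end{equation*}
By (\ref{FB3}), $du = \mu(B) \, d\rho$ along the tree. Integrating over $u$ and
using Proposition~\ref{PropC1} with $F = K$, we find that
$q g_0 d^{-t} D^2 \eta^2 \le A_k(Y) \le CDk$.
\end{proof}

The bound for $S_k$ shows that a first long block of zeros can rarely occur
later than this.

\begin{corollary} \label{CorC3}
Let $F/K$ be a finite extension, let $k, l, L \ge 1$, and let $x$ be a
preperiodic point with $[F(x):F] \le d^k$. Then
\begin{equation*}
\Prob\big[ \, \text{$I_l$ acts trivially on $F$}, \ \
x_0, \ldots, x_{k-1} \notin U_l, \ \ x_k \in W_L \, \big]
\ \le \ C k q^{l-L} \ .
\end{equation*}
\end{corollary}

\begin{proof}
Call the probability $\eta$, and let $Y$ and $N$ be as in
Proposition~\ref{PropC1}. We can assume $q^{L-l} \ge 2\nu$. If the condition
holds for $\tau F$ and $\tau x$, then the $I_l$-orbit of $\tau x$ is contained
in $\tau Y$. By Proposition~\ref{PropB3}(C), the pairs with first entry
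$\tau x$ contribute at least $(q^{L-l}/\nu - 1)(q-1) \log R$ to
$S_{k+1}(\tau Y)$. Once the restriction of $\tau$ to $F$ is fixed, $\tau x$ is
uniformly distributed in $\tau Y$. Hence Proposition~\ref{PropC1}, with $k+1$
in place of $k$, gives
\begin{equation*}
\eta N \cdot \frac{q^{L-l}}{2\nu} \log R \ \le \ C N (k+1) \ . \qedhere
\end{equation*}
\end{proof}

\section{An auxiliary curve.}
\label{SecD}

Corollary~\ref{CorC2} says nothing about correlations between parts of an
itinerary which are $\log_d(\deg(x))$ steps apart, or between different
cycles. In this section we show that two preperiodic points with strongly
correlated levels lie on a curve of controlled degree. We then determine when
a whole cycle of pairs can lie on such a curve.

\subsection{Construction of the curve.}

\begin{proposition} \label{PropD1}
Let $1 \le l \le L$. There is a nonzero $P_0 \in K[T_1,T_2]$, of degree less
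than $d^{3L}$ in each variable, such that for all preperiodic $x, y$ with
$P_0(x,y) \ne 0$,
\begin{equation*}
\Prob[x \in U_l, \ y \in U_L] \ \le \ C \theta^{l+L} \ .
\end{equation*}
\end{proposition}

\begin{proof}
Put $s = 3L$ and $u = d^{2L}$. Let $\cO_v$ be the ring of integers of $K_v$,
and let $\Lambda$ be the free $\cO_v$-module with basis
$\{e_j : 0 \le j < d^s\}$. Each $Q \in \Lambda$ satisfies $|Q| \le R^{ds}$ on
$\cK$.

Take $m \in \{l,L\}$. On $B(0,R^{1/q^{m-1}})$ we have $|f^i| \le R$ for
$i \le m-1$, and $|f^i| \le R^{d^{i-m+1}}$ for larger $i$. So on that disc,
each $Q \in \Lambda$ satisfies
\begin{equation*}
\log |Q| \ \le \ (ds + d^{s-m+1}) \log R \ .
\end{equation*}
Put $J_m = 2 d^{s-m+1} q^m = 2 d^{s+1} \theta^m$, and let $\Lambda_m$ consist
of the $Q \in \Lambda$ which vanish to order at least $J_m$ at $0$. The
quotient $\Lambda/\Lambda_m$ is free of rank at most $J_m$. The ratio of the
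radii of $B(0,R^{1/q^{m-1}})$ and $B(0,R^{1/q^m})$ is at least $R^{1/q^m}$. By
the Schwarz lemma, each $Q \in \Lambda_m$ therefore satisfies
\begin{equation*}
\log|Q| \ \le \ (ds - d^{s-m+1}) \log R \ \le \ (ds - u) \log R
\qquad \text{on $U_m$.}
\end{equation*}
Regard $\Lambda \otimes \Lambda$ as a module of polynomials in $T_1, T_2$, and
put
\begin{equation*}
\Lambda' \ = \ \Lambda_l \otimes \Lambda \ + \ \Lambda \otimes \Lambda_L
\ + \ a_d^u \, (\Lambda \otimes \Lambda) \ .
\end{equation*}
Each element of $\Lambda'$ is bounded by $R^{2ds}$ on $\cK \times \cK$, and by
$R^{2ds-u}$ on $U_l \times U_L$. The index of $\Lambda'$ in
$\Lambda \otimes \Lambda$ is at most $\#(\cO_v/a_d\cO_v)^{u J_l J_L}$, while
$\Lambda \otimes \Lambda$ has rank $d^{2s}$. By the pigeonhole principle,
$\Lambda'$ contains a nonzero polynomial
\begin{equation*}
P_0 = \sum_{j, j' < d^s} c_{jj'} \, e_j(T_1) e_{j'}(T_2), \qquad
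c_{jj'} \in \ZZ, \quad \log^+ |c_{jj'}|_{\infty} \le C u \theta^{l+L} \ .
\end{equation*}

Suppose $P_0(x,y) \ne 0$. Apply the product formula to its norm, using the
bounds just obtained at $v$ and (\ref{FC1}) at the other places. The result is
\begin{equation*}
u \cdot \Prob[x \in U_l, \ y \in U_L] \ \le \ C (s + u \theta^{l+L}) \ .
\end{equation*}
This suffices, since $s/u \le q^{2L}/d^{2L} \le \theta^{l+L}$.
\end{proof}

\subsection{Cycles on curves.}

For a $K$-irreducible curve $\Gamma \subset \PP^1 \times \PP^1$, let
$\alpha(\Gamma)$ and $\beta(\Gamma)$ be the degrees of its projections to the
two factors. By B\'ezout's theorem, two different $K$-irreducible curves
$\Gamma, \Gamma'$ have at most
\begin{equation} \label{FD1}
\alpha(\Gamma)\beta(\Gamma') + \alpha(\Gamma')\beta(\Gamma)
\end{equation}
geometric points in common. In particular, they coincide if they share a point
whose degree over $K$ exceeds (\ref{FD1}). The image $\Gamma'$ of $\Gamma$
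under $f^i \times f^j$ is again $K$-irreducible, and if $e$ is the degree of
$\Gamma \rightarrow \Gamma'$, then
\begin{equation} \label{FD2}
e \, \alpha(\Gamma') = d^i \alpha(\Gamma) \ , \qquad
e \, \beta(\Gamma') = d^j \beta(\Gamma) \ .
\end{equation}

\begin{proposition} \label{PropD2}
Let $0 \ne Q \in K[T_1,T_2]$ have degree at most $M$ in each variable. Let $x$
and $y$ be periodic points, each of degree greater than $2dM^2$, such that
$Q(x_i,y_i) = 0$ for all $i$. Then $y = f^s(x)$ or $x = f^s(y)$, for some
$s \ge 0$ with $d^s \le M$.
\end{proposition}

\begin{proof}
Choose a $K$-irreducible component $\Gamma_i$ of $Q = 0$ through $(x_i,y_i)$,
periodically in $i$. The curves $(f \times f)(\Gamma_i)$ and $\Gamma_{i+1}$
both contain $(x_{i+1},y_{i+1})$, so they coincide by (\ref{FD1}) and
(\ref{FD2}). Thus an iterate of $f \times f$ maps $\Gamma_0$ onto itself, and
permutes its geometric components. Any component through $(x,y)$ is therefore
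periodic. It is not vertical or horizontal, since $x$ and $y$ each have more
than $M$ conjugates. Now apply Proposition~\ref{PropB4}. The equation of the
component divides $Q$, so $d^s \le M$.
\end{proof}

\section{Degrees of periodic points.}
\label{SecE}

In this section we prove parts (A) and (B) of Theorem~\ref{ThmMain}.

\subsection{Choice of parameters.}

Note that $q\theta = (d-1)^2/d > 1$, because $d \ge 3$. Given an integer
$h \ge 2$, let $l$, and then $L$, be the least positive integers such that
\begin{equation} \label{FE1}
\theta^l \le h^{-2} \ , \qquad (q\theta)^L \ge h^2 q^l \ .
\end{equation}
Then $L > l$ and $q^L \ge h^2$. Moreover $d^L \le h^{c}$ for a number
$c = c(d)$. Let $P_0$ be given by Proposition~\ref{PropD1}, and put
\begin{equation*}
P(T_1,T_2) \ = \ P_0(T_1,f^2(T_2)) \ .
\end{equation*}
It is nonzero, of degree at most $M = d^{3L+2}$ in each variable. We collect
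our three estimates in the form in which they will be used.

\begin{lemma} \label{LemE1}
Let $x$ and $y$ be preperiodic.

$A)$ If $d^{t+3L} \le \deg(x) \le d^h$, and $\cA$ is defined by a condition on
the first $t$ symbols, then
$|\, \Prob[x \in \cA] - \mu(\cA) \,| \le C \theta^L/h^2$.

$B)$ If $P(x,y) \ne 0$, then
$\Prob[x \in U_l, \ y \in W_L] \le C \theta^L/h^2$.

$C)$ If $1 \le k \le h$ and $[F(x):F] \le d^k$, the probability in
Corollary~\ref{CorC3} is at most $C \theta^L/h$.
\end{lemma}

\begin{proof}
In (A), the square of the error is at most $C h d^{-3L}$ by
Corollary~\ref{CorC2}, and $d^{3L} \theta^{2L} = d^L q^{2L} \ge h^5$. Part (B)
follows from Proposition~\ref{PropD1} and (\ref{FE1}), since
$f^2(W_L) \subset U_L$. Part (C) follows from Corollary~\ref{CorC3}, since
$q^{l-L} \le \theta^L/h^2$.
\end{proof}

\subsection{A single cycle.}

\begin{proof}[Proof of Theorem \ref{ThmMain}(A)]
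Let $x$ have period $n$ and degree $D$. Put $k = \lceil \log_d D \rceil$, so
that $d^{k-1} < D \le d^k$ and $k \le n$. By Northcott's theorem, $k$ is as
large as we wish if $n$ is large. Choose the parameters above with $h = k$;
thus $L = O(\log k)$.

We claim that
\begin{equation} \label{FE2}
P(x_i,x_k) = 0 \qquad \text{for some $i$ with $0 \le i < 4L+4$.}
\end{equation}
Suppose not. Then Lemma~\ref{LemE1}(B) gives
\begin{equation} \label{FE3}
\Prob[x_i \in U_l, \ x_k \in W_L] \ \le \ C \theta^L/k^2
\end{equation}
for $0 \le i < 4L+4$. If $4L+4 \le i < k$, the condition in (\ref{FE3})
involves only the first $k-i+L+3 \le k-1-3L$ symbols in the itinerary of
$x_i$, a point of degree $D$. So (\ref{FE3}) holds for these $i$ as well, by
Lemma~\ref{LemE1}(A) and (\ref{FB2}). Adding these $k$ estimates to the one
given by Lemma~\ref{LemE1}(C) with $F = K$, we get
\begin{equation*}
\Prob[x_k \in W_L] \ \le \ C \theta^L/k \ .
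\end{equation*}
On the other hand, Lemma~\ref{LemE1}(A), applied to $x_k$ with $t = L+3$, gives
\begin{equation*}
\Prob[x_k \in W_L] \ \ge \ d^{-3} \theta^L - C \theta^L/k^2 \ .
\end{equation*}
For large $k$ these are incompatible, which proves (\ref{FE2}).

Put
\begin{equation*}
Q(T_1,T_2) \ = \ \prod_{i=0}^{4L+3} P(f^i(T_1),T_2) \ .
\end{equation*}
It has degree at most $d^{7L+6}$ in each variable. Every point of the cycle has
degree $D$, so (\ref{FE2}) applies to each of them, with the same $k$ and $P$.
Hence $Q(x_j,x_{j+k}) = 0$ for all $j$. For large $k$ we have
$D > 2d^{14L+13}$, and Proposition~\ref{PropD2} shows that $x_k = x_s$ or
$x = x_{k+s}$, where $0 \le s \le 7L+6 < k$. Thus $n$ divides one of the
positive integers $k \pm s$, and $n \le k+7L+6$. Consequently
\begin{equation*}
d^n \ \le \ d^7 k^{7c} D \ \le \ d^7 n^{7c} D \ .
\end{equation*}
So $D \ge d^n/n^{\kappa_1}$ for large $n$, where $\kappa_1 = 7c+1$.
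\end{proof}

\subsection{Two cycles.}

\begin{proof}[Proof of Theorem \ref{ThmMain}(B)]
Let $x$ and $y$ have period $n$, where $n$ is large. Choose the parameters with
$h = n$, and put
\begin{equation*}
k \ = \ n - \lceil \kappa_1 \log_d n \rceil - 4L - 3 \ .
\end{equation*}
Then $d^k \ge d^n/n^{\kappa_2}$, where $\kappa_2 = \kappa_1 + 4c + 1$. Assume
that $[K(x,y):K(x)] \le d^k$. We will show that $x$ and $y$ lie in the same
cycle.

By Theorem~\ref{ThmMain}(A), $\deg(y) \ge d^{k+4L+3}$. So
Lemma~\ref{LemE1}(A) applies to $y$ with $t = k+L+3$, and together with
(\ref{FB2}) it gives
\begin{equation} \label{FE4}
\Prob[y_0, \ldots, y_{k-1} \notin U_l, \ \ y_k \in W_L]
\ \ge \ d^{-3} \theta^L - C \theta^L/n \ .
\end{equation}
Suppose $P(x_j,y_k) \ne 0$ for all $j$. By Lemma~\ref{LemE1}(B), the conjugates
of $(x,y)$ for which the cycle of $x$ meets $U_l$ contribute at most
$C\theta^L/n$ to the left side of (\ref{FE4}). For the other conjugates, $I_l$
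fixes $x$, by Proposition~\ref{PropB3}(B). They contribute at most
$C\theta^L/n$, by Lemma~\ref{LemE1}(C) applied to $y$ and $F = K(x)$. This
contradicts (\ref{FE4}).

The same reasoning applies to each point in the cycle of $y$. Hence for
$0 \le i < n$ there is an integer $j(i)$ with
\begin{equation*}
P(x_{j(i)},y_i) \ = \ 0 \ .
\end{equation*}
After changing the $j(i)$ by multiples of $n$, we can assume that the numbers
$\delta_i = j(i+1) - j(i) - 1$ satisfy $|\delta_i| \le n/2$ for
$0 \le i < n-1$.

We will now show that $j(i) - i$ is nearly constant. Let $\Gamma_i$ be a
$K$-irreducible component of $P = 0$ through $(x_{j(i)},y_i)$. Since $x$ and
$y$ have degree greater than $M$, both $\alpha(\Gamma_i)$ and
$\beta(\Gamma_i)$ lie between $1$ and $M$. Write
$\delta_i^{\pm} = \max(\pm\delta_i,0)$. The curves
\begin{equation*}
(f^{1+\delta_i^+} \times f)(\Gamma_i) \qquad \text{and} \qquad
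(f^{\delta_i^-} \times \mathrm{id})(\Gamma_{i+1})
\end{equation*}
both contain $(x_{j(i)+1+\delta_i^+},y_{i+1})$. This point has degree at least
$d^n/n^{\kappa_1}$, whereas by (\ref{FD2}) the bound (\ref{FD1}) for these two
curves is at most $2 d^{n/2+1} M^2$. As $M = n^{O(1)}$, the curves coincide.
Using (\ref{FD2}) again, we find that
\begin{equation*}
\frac{\alpha(\Gamma_{i+1})}{\beta(\Gamma_{i+1})} \ = \
d^{\delta_i} \, \frac{\alpha(\Gamma_i)}{\beta(\Gamma_i)} \ .
\end{equation*}
All these ratios lie between $1/M$ and $M$. Hence, with $m = 6L+4$,
\begin{equation*}
|j(i) - j(0) - i| \ = \ |\delta_0 + \cdots + \delta_{i-1}| \ \le \ m
\qquad \text{for $0 \le i < n$.}
\end{equation*}

Put $z = x_{j(0)-m}$ and $Q(T_1,T_2) = \prod_{j=0}^{2m} P(f^j(T_1),T_2)$. Then
$Q(z_i,y_i) = 0$ for $0 \le i < n$, and hence for all $i$. The degree of $Q$ is
$n^{O(1)}$, so by Theorem~\ref{ThmMain}(A) and Proposition~\ref{PropD2}, the
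points $z$ and $y$ lie in the same cycle.
\end{proof}

\section{Alternating groups.}
\label{SecF}

In this section we deduce Theorem~\ref{ThmMain}(C) and
Corollary~\ref{CorMain}. Part (B) of the theorem says that the stabilizer of a
cycle has only large orbits on the other cycles, while the groups $I_l$ supply
elements which move few cycles. We first show that these two properties force a
permutation group to be large.

\subsection{A lemma on permutation groups.}

We will use two classical results. The first is Bochert's theorem
(\cite{Boc}; see also \cite{Sch}): in a doubly transitive group of degree $m$
which does not contain the alternating group, each nontrivial element moves at
least $m/4-1$ points. The second is Scott's lemma \cite{Sco}: if a proper
subgroup of a finite product of nonabelian finite simple groups projects onto
each factor, then its projection to some two factors is the graph of an
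isomorphism.

\begin{lemma} \label{LemF1}
Let $G$ be a group of permutations of a set $\Omega$ with $r$ elements. Let
$0 < \epsilon < 1$ satisfy $\epsilon^2 r \ge 1000$. Call an element of $G$
\emph{small} if it moves at most $\epsilon^2 r/10$ points. Suppose that for
each $\omega \in \Omega$,

$A)$ each orbit of the stabilizer $G_{\omega}$ on
$\Omega \backslash \{\omega\}$ has at least $\epsilon r$ points, and

$B)$ some small element moves $\omega$.

\noindent Then there is a $G$-invariant partition of $\Omega$ into sets
$\Sigma_1, \ldots, \Sigma_J$, each with more than $\epsilon r$ points, such that
$G$ contains $\prod_i \Alt(\Sigma_i)$.
\end{lemma}

\begin{proof}
Let $H$ be the normal subgroup generated by the small elements, and let the
$\Sigma_i$ be its orbits. They are the components of the $G$-invariant graph in
which two distinct points are joined if a small element takes one to the other.
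The set of neighbors of $\omega$ is nonempty and stable under $G_{\omega}$, so
it has at least $\epsilon r$ points. Thus $\#\Sigma_i > \epsilon r$ and
$J < 1/\epsilon$. Along a shortest path, the vertices in positions
$0, 3, 6, \ldots$ have disjoint sets of neighbors, so each component has
diameter less than $3/\epsilon$. It follows that any point of a component can
be taken to any other by an element of $H$ which moves at most
$\frac{3}{10} \epsilon r$ points.

Fix a component $\Sigma$, a point $\omega \in \Sigma$, and an orbit $\Delta$ of
$G_{\omega}$ in $\Sigma \backslash \{\omega\}$. For
$\omega' = \sigma\omega \in \Sigma$, put $\Delta(\omega') = \sigma\Delta$; this
does not depend on the choice of $\sigma \in G$. By the previous paragraph and
(A), $\#(\Delta \cap \Delta(\omega')) \ge \frac{7}{10} \#\Delta$ for each
$\omega' \in \Sigma$. By transitivity, each point of $\Sigma$ lies in
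$\Delta(\omega')$ for exactly $\#\Delta$ choices of $\omega'$. So the average
size of these intersections is $(\#\Delta)^2/\#\Sigma$, and
$\#\Delta \ge \frac{7}{10} \#\Sigma$. There can only be one such orbit
$\Delta$. Hence the stabilizer of $\Sigma$ acts doubly transitively on it.

Some small element acts nontrivially on $\Sigma$, and it moves fewer than
$\#\Sigma/10$ points. By Bochert's theorem the stabilizer of $\Sigma$ induces
$\Alt(\Sigma)$ or $\Sym(\Sigma)$. The same is then true of its normal subgroup
$H$. Thus the commutator subgroup $H'$ of $H$ lies in
$\prod_i \Alt(\Sigma_i)$ and projects onto each factor.

Suppose $H'$ is not the whole product. By Scott's lemma, two factors are linked
by an isomorphism. Since their degrees exceed $6$, it is induced by a bijection
between the two components. So for some $\omega$, the group $H'_{\omega}$ fixes
a point other than $\omega$. Its set of fixed points is stable under
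$G_{\omega}$, and so has more than $\epsilon r > J$ elements. Two of these lie
in the same $\Sigma_i$, on which $H'$ is doubly transitive. This gives
\begin{equation*}
r \ \ge \ [H':H'_{\omega}] \ \ge \ \#\Sigma_i (\#\Sigma_i - 1)
\ > \ (\epsilon r)^2/2 \ > \ r \ ,
\end{equation*}
which is impossible.
\end{proof}

\subsection{Completion of the proofs.}

\begin{proof}[Proof of Theorem \ref{ThmMain}(C)]
Take $\kappa = \kappa_2$, and put $\epsilon = n^{-\kappa}$ and
$r = \#\Omega_n \le d^n/n$. For large $n$ we have $\epsilon^2 r \ge 1000$. We
will apply Lemma~\ref{LemF1} to the image of $\Gal(\Kbar/K)$ in
$\Sym(\Omega_n)$.

If $x$ and $y$ lie in different cycles, the cycle of $y$ has at least
$[K(x,y):K(x)]/n \ge \epsilon r$ conjugates over $K(x)$, by
Theorem~\ref{ThmMain}(B). This is hypothesis (A).

For hypothesis (B), now let $l$ be least with $2n\theta^l \le \epsilon^2/10$,
and let $L$ be least with $q^{L-l} > \nu n$. Both are $O(\log n)$. By
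Theorem~\ref{ThmMain}(A), for $t = L+1$ the error in Corollary~\ref{CorC2} is
exponentially small in $n$, while $\theta^l$ and $\theta^L$ are bounded below by
a fixed negative power of $n$. Hence for large $n$, each point $x$ of period
$n$ satisfies
\begin{equation*}
\Prob[x \in U_l] \ \le \ 2\theta^l \ , \qquad \Prob[\ell(x) = L] \ > \ 0 \ .
\end{equation*}
By the first inequality, at most $2n\theta^l r$ cycles meet $U_l$. So by
Proposition~\ref{PropB3}(B), each element of $I_l$ is small. By the second,
each cycle has a conjugate containing a point of level $L$. By
Proposition~\ref{PropB3}(A) the $I_l$-orbit of that point has more than $n$
elements, so $I_l$ does not preserve its cycle. Since conjugates of small
elements are small, (B) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorMain}]
Part (A) follows from Theorem~\ref{ThmMain}(A), since $\Phi_n$ has degree at
most $d^n$.

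For (B), each point of period $n \le \log_d D$ has degree at most $D$, which
gives the lower bound. If a point of large period $n$ has degree at most $D$,
then $d^n \le n^{\kappa} D$, so $d^n \ll D (\log D)^{\kappa}$. Summing $d^n$ over
these $n$ gives the upper bound.

For (C), put $r = \#\Omega_n$. By Theorem~\ref{ThmMain}(C),
\begin{equation*}
2^{-n^{\kappa}} \Big( \frac{r}{3 n^{\kappa}} \Big)^{r} \ \le \
\prod_{i=1}^J \frac{(\#\Omega_{n,i})!}{2} \ \le \ [K_n:K] \ \le \ n^r \, r! \ .
\end{equation*}
Since $r \sim d^n/n$, the logarithms of both ends are asymptotic to
$d^n \log d$.

For (D), if $x$ has large period $n$ and its cycle lies in $\Omega_{n,i}$, then
$\Alt(\Omega_{n,i})$ is a subquotient of the Galois group of the normal closure
of $K(x)/K$. So that group is not solvable.
\end{proof}

\begin{thebibliography}{F-RL}

\bibitem[Bak]{Bak} M. Baker, \emph{A lower bound for average values of
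dynamical Green's functions}, Math. Res. Lett. 13 (2006), 245--257.

\bibitem[B-R]{B-R} M. Baker and R. Rumely, \emph{Potential Theory and Dynamics
on the Berkovich Projective Line}, Math. Surveys and Monographs 159, Amer.
Math. Soc., 2010.

\bibitem[Ben]{Ben} R. Benedetto, \emph{Preperiodic points of polynomials over
global fields}, J. Reine Angew. Math. 608 (2007), 123--153.

\bibitem[Boc]{Boc} A. Bochert, \emph{Ueber die Classe der transitiven
Substitutionengruppen}, Math. Ann. 40 (1892), 176--193.

\bibitem[Bou]{Bou} T. Bousch, \emph{Sur quelques probl\`emes de dynamique
holomorphe}, Thesis, Universit\'e de Paris-Sud, 1992.

\bibitem[F-RL]{F-RL} C. Favre and J. Rivera-Letelier, \emph{\'Equidistribution
quantitative des points de petite hauteur sur la droite projective}, Math. Ann.
335 (2006), 311--361.

\bibitem[F-P]{F-P} A. Ferraguti and C. Pagano, \emph{$K^{\mathrm{ab}}$ has the
Bogomolov property for canonical heights}, arXiv:2609.24938.

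\bibitem[Kru]{Kru} D. Krumm, \emph{A finiteness theorem for specializations of
dynatomic polynomials}, arXiv:1805.11152.

\bibitem[Loo]{Loo} N. Looper, \emph{A Bogomolov property for the canonical
height of maps with superattracting periodic points}, preprint, 2021.

\bibitem[M-S]{M-S} A. Medvedev and T. Scanlon, \emph{Invariant varieties for
polynomial dynamical systems}, Ann. of Math. 179 (2014), 81--177.

\bibitem[Mor]{Mor} P. Morton, \emph{Galois groups of periodic points},
J. Algebra 201 (1998), 401--428.

\bibitem[Ngu]{Ngu} K. Nguyen, \emph{Some arithmetic dynamics of diagonally
split polynomial maps}, Int. Math. Res. Not. (2015); arXiv:1304.3052.

\bibitem[R-B]{R-B} R. Rumely and M. Baker, \emph{Analysis and dynamics on the
Berkovich projective line}, arXiv preprint, July 2004.

\bibitem[Sch]{Sch} B. Schomburg, \emph{Bochert's results on the minimal degree
of multiply transitive permutation groups}, arXiv:2209.12049.

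\bibitem[Sco]{Sco} L. Scott, \emph{Representations in characteristic $p$},
Proc. Sympos. Pure Math. 37, Amer. Math. Soc., 1980, 319--331.

\bibitem[Sil]{Sil} J. Silverman, \emph{The Arithmetic of Dynamical Systems},
Graduate Texts in Mathematics 241, Springer, 2007.

\bibitem[Y-D]{Y-D} J. W. Yap and T.-C. Dinh, \emph{Lower bounds for Galois
orbits of periodic points for polarized endomorphisms}, arXiv:2512.02343.

\end{thebibliography}

\end{document}
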